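\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BA}{\mathbb A}\newcommand{\BB}{\mathbb B}\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}\newcommand{\BG}{\mathbb G}\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\bsl}{\backslash}\newcommand{\wh}{\widehat}\newcommand{\ol}{\overline}
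\newcommand{\SU}{\mathrm{SU}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\Sz}{\mathrm{Sz}}
\newcommand{\sus}{\mathrm{ss}}\newcommand{\perf}{\mathrm{perf}}\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[A congruence subgroup property away from $p$]{A congruence subgroup property away from $p$ for complex hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the fundamental groups of integral models of compact unitary Shimura varieties of odd dimension $n\geq 5$ at certain places of exotic good reduction: every finite \'etale cover is a congruence cover. The corresponding lattices in $\SU(n,1)$ do not have the congruence subgroup property, but it follows that they have it for all finite quotients of order prime to the residue characteristic. With two such places, they have it for all finite solvable quotients. The main ingredient in the proof is a Lefschetz theorem for the supersingular locus, which moves the question to an arithmetic group of higher rank.
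\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F\neq\BQ$ be a totally real field and $E/F$ a CM extension. Let $V$ be a hermitian space over $E$ that has signature $(n,1)$ at one real place of $F$ and is positive definite at the others. A congruence subgroup $\Gamma$ of $G=\SU(V)$ acts cocompactly on the complex unit ball $\BB$ of dimension $n$. Serre \cite{Ser70} predicted that the congruence subgroup property fails in real rank one. For these lattices it does fail, since $\Gamma$ has a subgroup of finite index with infinite abelianization, by Kazhdan \cite{Kaz77}. The remaining problem is to recognize the congruence covers among all finite covers of $\Gamma\bsl\BB$.

For modular curves, they are recognized by integrality. This is the unbounded denominators conjecture, proved by Calegari, Dimitrov and Tang \cite{CDT25}. The fundamental groups of integral models of modular curves were then studied by Bost and Charles \cite{BC22}. Both works use expansions at a cusp. For a compact Shimura variety, one asks instead:
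\begin{equation}\label{problem}
\textit{is every finite \'etale cover of the integral model a congruence cover?}
\end{equation}

Our main result answers \eqref{problem} affirmatively for $\Gamma\bsl\BB$ when $n\geq5$ is odd and $\Gamma$ has $\pi$-modular level at one suitable place ramified in $E$. The level at the other places is arbitrary, and only the model at that one place is needed. Since this model is smooth and proper, we obtain a statement about $\Gamma$ alone. If $p$ is the residue characteristic, then every finite quotient of $\Gamma$ of order prime to $p$ is a congruence quotient.

The closest earlier results that we know are the following. Calegari and Dunfield \cite{CD06} constructed a $3$-adic tower of arithmetic hyperbolic $3$-manifolds, and Boston and Ellenberg \cite{BE06} showed that the pro-$3$ completion of the underlying lattice is analytic. This concerns one prime and one lattice. For congruence lattices in $\SU(n,1)$ defined by suitable division algebras, Clozel \cite{Clo93} proved the vanishing of the first Betti number, and Klingler \cite{Kli13} proved rigidity results for representations of dimension less than $n$. The theorem of Caraiani and Scholze \cite{CS17} controls the generic part of the torsion cohomology of compact unitary Shimura varieties. None of these determines all quotients of order prime to $p$, and as far as we know, the results below are new even for abelian quotients.

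We now state the main result and three applications. Then we describe the proof.

\subsection{Main result}
Assume from now on that $\dim V=n+1=2m$ with $m\geq3$.

\subsubsection{Exotic places}
\begin{defn}\label{exotic}
A finite place $v$ of $F$ of residue characteristic $p$ is \emph{exotic} if
\begin{itemize}
\item[(1)] $p$ is odd and unramified in $F$, and $F_v=\BQ_p$;
\item[(2)] $v$ is ramified in $E$, and the other places of $F$ over $p$ are split in $E$;
\item[(3)] the hermitian space $V_v$ is split.
\end{itemize}
\end{defn}

Let $v$ be exotic and $\pi$ a uniformizer of $E_v$ with $\ol\pi=-\pi$. By (3), there is a $\pi$-modular lattice $\Lambda\subset V_v$, i.e., one with dual lattice $\pi^{-1}\Lambda$. We fix $\Lambda$, and let $K_v\subset G(F_v)$ be its stabilizer. We say that a congruence subgroup $\Gamma$ has \emph{$\pi$-modular level at $v$} if
$$\Gamma=G(F)\cap K,\qquad K=K_vK^v,$$
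for some open compact subgroup $K^v$ of the finite adelic points of $G$ away from $v$.

Examples exist for all $F$ and $m$. Indeed, take finitely many odd primes that split completely in $F$, and one place over each. By weak approximation and the classification of hermitian spaces, there are $E$ and $V$ for which all these places are exotic.

\subsubsection{Fundamental groups}
Let $v$ be exotic and $k=\ol\BF_p$. For a small level $U=U_vU^v$ (see \ref{small}), we have a torsion-free congruence subgroup $\Gamma_U$ of $\pi$-modular level at $v$. By Rapoport, Smithling and W.~Zhang \cite{RSZ20}, $\Gamma_U\bsl\BB$ has a smooth projective model $\cX_U^\circ$ over a complete discrete valuation ring with residue field $k$. See \ref{moduli}.

\begin{thm}\label{main}
The natural surjections from the profinite completion $\wh\Gamma_U$ induce isomorphisms
$$\pi_1(\cX^\circ_{U,k})\cong\pi_1(\cX_U^\circ)\cong U^v\cap G(\BA_f^v).$$
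In other words, a connected finite cover of $\Gamma_U\bsl\BB$ extends to a finite \'etale cover of $\cX_U^\circ$ if and only if it is defined by a congruence subgroup of $\pi$-modular level at $v$.
\end{thm}

\begin{thm}\label{csp}
Let $\Gamma$ have $\pi$-modular level at an exotic place over $p$. Then every normal subgroup of $\Gamma$ of finite index prime to $p$ is a congruence subgroup. In particular, so is every subgroup of index less than $p$.
\end{thm}

\begin{rmk}
(1) By Kazhdan's theorem, neither the condition on the index nor the condition on the level can be dropped from Theorem \ref{csp}.

(2) We do not settle \eqref{problem} for all compact Shimura varieties. In particular, we do not treat even $n$, or $n=1,3$, or lattices without $\pi$-modular level at an exotic place.
\end{rmk}

\subsection{Applications}
With two exotic places, no condition on the order of a solvable quotient is needed.

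\begin{cor}\label{solvable}
Let $\Gamma=G(F)\cap K$ have $\pi$-modular level at two different exotic places. Then every finite solvable quotient of $\Gamma$ is a congruence quotient. In particular, $H_1(\Gamma,\BZ)$ is the finite group $K^\ab$.
\end{cor}

The work \cite{CD06} was motivated by a question of Cooper on homology $3$-spheres of large injectivity radius. In complex hyperbolic geometry we obtain examples with integral coefficients.

\begin{cor}\label{perfect}
There are closed complex hyperbolic manifolds $M$ of complex dimension $13$ with $H_1(M,\BZ)=0$ and arbitrarily large injectivity radius.
\end{cor}

Finally, we have superrigidity in a range that grows with $p$.

\begin{cor}\label{superrigid}
Let $\Gamma$ be as in Theorem \ref{csp}, $L$ a number field and $r<[L(\mu_p):L]$. Then every homomorphism $\Gamma\to\GL_r(L)$ agrees on a subgroup of finite index with an algebraic representation of $\Res_{F/\BQ}G$ over $L$.
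\end{cor}

\subsection{Sketch of the proof}
Let $X$ be the special fiber of the model. Its supersingular locus $X^\sus$ has dimension $m-1$. First, we show by a chain of Hasse invariants that $X^\sus$ is the common zero set of $m$ sections of an ample line bundle. Since $m<\dim X$, an \'etale cover of $X$ that splits over $X^\sus$ splits everywhere.

Second, $X^\sus$ is uniformized by a Rapoport--Zink space $\cN$. The irreducible components of $\cN$ are rational up to inseparability, and they are glued along a Bruhat--Tits building. We deduce that every finite \'etale cover of $\cN$ splits.

Thus the covers of $X$ are controlled by the groups that uniformize $X^\sus$. These are $\{v\}$-arithmetic subgroups of a totally definite inner form $J$ of $G$, which agrees with $G$ at all finite places except $v$. While $G$ has real rank one, $J$ has rank $m-1\geq2$ at $v$, and the congruence subgroup property for $J$ is known.

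The use of supersingular points to control covers in characteristic $p$ goes back to Ihara \cite{Iha75}. Our Hasse invariants are modeled on those for the height stratification of K3 surfaces \cite{GK00,Ogu01}.

\section{Notations and conventions}

\subsection{}
Let $\BA_f$ be the ring of finite adeles of $F$, and $\BA_f^v$ its component away from $v$. Let $H=U(V)$, so that $G\subset H$. Until \ref{proofcor}, we fix an exotic place $v$, together with $p,\pi$ and $\Lambda$. Note that $\pi^2\in p\BZ_p^\times$.

By strong approximation, $G(F)$ is dense in $G(\BA_f)$. So $\Gamma=G(F)\cap K$ is dense in $K$, and the congruence subgroups of $\Gamma$ correspond to the open subgroups of $K$. For a profinite group, abelianization and perfectness refer to the closed commutator subgroup.

\subsection{}\label{small}
Let $U_v\subset H(F_v)$ be the stabilizer of $\Lambda$. For every other place $w$ over $p$, fix a self-dual lattice in $V_w$. A \emph{small level} is a group $U=U_vU^v$ with
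$$U^v=U^p\prod_{w\mid p,\ w\neq v}U_w\subset H(\BA_f^v),$$
where $U^p$ is a neat open compact subgroup away from $p$, and $U_w$ is a principal congruence subgroup of the stabilizer of the fixed lattice. As $U'$ runs over the small levels that are normal in $U$, the groups $U'^v$ form a basis of neighborhoods of $1$.

Let $\Gamma_U=H(F)\cap U$. The determinant of an element of $\Gamma_U$ is a unit of absolute value $1$ at all infinite places, so a root of unity. By neatness, $\Gamma_U$ is torsion-free and contained in $G(F)$. In particular, it is the fundamental group of $\Gamma_U\bsl\BB$.

\subsection{}
A finite \'etale cover of a locally noetherian scheme is \emph{split} if, over each connected component of the base, it is a disjoint union of copies of that component. Closed subsets of $k$-schemes carry the reduced structure, and a point means a $k$-point. We write $Z^\perf$ for the perfection of $Z$, and $\sigma$ for the Frobenius on Witt vectors.

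\section{Integral models}
In this section, we first recall the integral models. Then we construct Hasse invariants on their special fibers. Finally, we prove the Lefschetz theorem for the supersingular locus.

\subsection{Moduli spaces}\label{moduli}
Fix an isomorphism $\BC\cong\BC_p$ under which the real place where $V$ is indefinite induces $v$. Choose a CM type of $E$ such that, for each place $w\neq v$ over $p$, all its members over $w$ induce the same place of $E$. Let $\cO\subset\BC_p$ be the ring of integers of the compositum of $W(k)[1/p]$ and the Galois closure of $E$.

Rapoport, Smithling and W.~Zhang define a moduli space of tuples $(A_0,\iota_0,\lambda_0,A,\iota,\lambda,\ol\eta)$. Here $A_0$ is a polarized abelian scheme with complex multiplication by $E$, of type determined by our choice, $A$ is a polarized abelian scheme of dimension $2m[F:\BQ]$ with an action of $\cO_E\otimes\BZ_{(p)}$, and $\ol\eta$ is a $U^p$-level structure. We use the model for a $\pi$-modular lattice at a ramified place, which is type (2) in \cite[4.4]{RSZ20}. Fix $(A_0,\iota_0,\lambda_0)$ over $\cO$ and take the fiber over it.

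For a place $w\neq v$ over $p$, the signature condition and our choice of CM type make $A[w^\infty]$ the product of an \'etale $p$-divisible group and its dual. The same holds for $A_0$. So a $U_w$-level structure on the \'etale factors defines a finite \'etale cover. We let $\cX_U$ be the resulting scheme over $\cO$.

\begin{thm}[{\cite[4.4]{RSZ20}, \cite[Section 5]{RSZ21}}]\label{RSZ}
Let $U$ be a small level.

(1) The scheme $\cX_U$ is smooth and proper over $\cO$ of relative dimension $n$, and
$$\cX_U(\BC)=H(F)\bsl\left(\BB\times H(\BA_f)/U\right).$$
The transition morphisms between small levels are finite \'etale.

(2) The $p$-divisible group $\cG=A[v^\infty]$ has height $4m$ and dimension $2m$. It has an action of $\cO_{E_v}$, and a polarization with kernel $\cG[\pi]$ whose Rosati involution sends $\pi$ to $-\pi$. At every point of the special fiber, $\pi$ acts on $\Lie\cG$ with rank exactly $1$.
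\end{thm}

The last assertion is the combination of the wedge condition and the spin condition. Properness uses $F\neq\BQ$.

Let $X=X_U$ be the special fiber of $\cX_U$, and $X^\sus\subset X$ the locus where $\cG$ is supersingular. By (1), the connected components of $\cX_U$, of $X_U$ and of $\cX_U(\BC)$ correspond to each other. Let $\cX_U^\circ$ be the one corresponding to $\Gamma_U\bsl\BB$. The Hodge bundle $\det(\Lie A)^\vee$ is ample, as $\cX_U$ is finite over a moduli space of polarized abelian varieties.

\subsection{Hasse invariants}

\subsubsection{An ample line bundle}
Since $X$ is reduced, Theorem \ref{RSZ} (2) shows that
$$\cL:=\pi\Lie\cG$$
is a line subbundle of $\Lie\cG$ on $X$.

Let $M$ be the covariant Dieudonn\'e module of $\cG$ over $X^\perf$. It is a locally free $W(\cO_{X^\perf})$-module of rank $4m$, compatible with base change. It has a $\sigma$-linear operator $\mathsf F$ and a $\sigma^{-1}$-linear operator $\mathsf V$. They commute with $\pi$, and satisfy $\mathsf{FV}=\mathsf{VF}=p$ and $M/\mathsf VM=\Lie\cG$. At each point $x$, the module $M_x$ is free of rank $2m$ over the discrete valuation ring $W(k)[\pi]$. So $M/\pi M$ is a vector bundle of rank $2m$.

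Multiplication by $\pi$ followed by reduction modulo $\mathsf VM$ gives a surjection $M\to\cL$. Since $\pi y\in\mathsf VM$ is equivalent to $\mathsf Fy\in\pi M$, we have
\begin{equation}\label{ML}
\cL=M/M',\qquad M'=\{y\in M:\mathsf Fy\in\pi M\}.
\end{equation}
The same formula holds over the perfection of any closed subset of $X$.

\begin{lem}\label{ample}
The line bundle $\cL^{-1}$ is ample.
\end{lem}
\begin{proof}
The polarization of $\cG$ is the composition of $\pi$ and an isomorphism $\cG\cong\cG^\vee$. This isomorphism gives a perfect symmetric pairing on $M$ such that
$$(\pi y,z)=-(y,\pi z),\qquad(\mathsf Vy,\mathsf Vz)=p\,\sigma^{-1}(y,z).$$
So $P=\pi M/pM$ and $Q=\mathsf VM/pM$ are Lagrangian subbundles of $D=M/pM$.

Multiplication by $\pi$ and the pairing give $P\cong D/P\cong P^\vee$. Thus $(\det P)^2$ is trivial. The image of $P$ in $D/Q=\Lie\cG$ is $\cL$, so $P/(P\cap Q)\cong\cL$. The pairing then identifies $Q/(P\cap Q)$ with $\cL^{-1}$, and $Q$ with $(\Lie\cG)^\vee$. Hence
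$$\det(\Lie\cG)^\vee\cong\det Q\cong\det P\otimes\cL^{-2}.$$
The other factors of $A[p^\infty]$ are ordinary everywhere, so their Hodge line bundles are torsion by the classical Hasse invariant. As $\Pic(X^\perf)=\Pic(X)[1/p]$, the ample bundle $\det(\Lie A)^\vee$ equals $\cL^{-2}$ in $\Pic(X)_\BQ$.
\end{proof}

\subsubsection{Equations of the supersingular locus}
For $h\geq1$, let
$$Z_h=\{x\in X:\mathsf F^iM_x\subset\pi^{i-1}M_x\text{ for }1\leq i\leq h\},\qquad u_h=\pi^{1-h}\mathsf F^h.$$
In particular, $Z_1=X$.

\begin{lem}\label{hasse}
The set $Z_h$ is closed, and $u_h$ preserves $M$ over $Z_h^\perf$. It induces a section $\mathrm{Ha}_h$ of $\cL^{1-p^h}$ over $Z_h^\perf$, whose zero set is $Z_{h+1}$.
\end{lem}
\begin{proof}
The first sentence holds for $h=1$. Assume it for $h$. Since $u_h$ commutes with $\mathsf F$ and $\pi$, it preserves $M'$. By \eqref{ML}, it induces a $p^h$-linear endomorphism of $\cL$, i.e., a section $\mathrm{Ha}_h$ of $\cL^{1-p^h}$. This section vanishes at $x$ if and only if $u_hM_x\subset M'_x$. This means $\mathsf Fu_hM_x\subset\pi M_x$, i.e., $x\in Z_{h+1}$. So $Z_{h+1}$ is closed.

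Over $Z_{h+1}^\perf$, the map $\mathsf Fu_h:M\to M/\pi M$ takes values in a vector bundle on a reduced scheme, and vanishes at every point. So it is zero, and $u_{h+1}=\pi^{-1}\mathsf Fu_h$ preserves $M$.
\end{proof}

\begin{lem}\label{slopes}
We have $X^\sus=Z_{m+1}$.
\end{lem}
\begin{proof}
Let $x\in Z_h-Z_{h+1}$. Then $u_h$ is bijective on the quotient $\cL_x$ of $M_x/\pi M_x$, so it is not topologically nilpotent on $M_x$. Hence $0$ is a slope of $u_h$, and
$$s=\frac{h-1}{2h}<\frac12$$
is a slope of $\mathsf F$. In particular, $x\notin X^\sus$. Let $a\geq1$ be the dimension over $W(k)[\pi,1/p]$ of the part of slope $s$. The determinant of $\mathsf F$ on this part has $\pi$-adic valuation $2sa=a-a/h$. So $h$ divides $a$. By the polarization, the part of slope $1-s$ also has dimension $a$. Thus $h\leq a\leq m$.

It follows that $X^\sus\subset Z_{m+1}$ and that $Z_{m+1}=\bigcap_hZ_h$. At a point of this intersection, all slopes of $\mathsf F$ are at least $1/2$. By the polarization, they are all equal to $1/2$.
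\end{proof}

\begin{prop}\label{equations}
There are $m$ sections of a very ample line bundle on $X$ whose common zero set is $X^\sus$.
\end{prop}
\begin{proof}
Some power of $\mathrm{Ha}_h$ descends from $Z_h^\perf$ to $Z_h$. By Lemma \ref{ample} and Serre vanishing, a further power extends to a section $s_h$ of a positive power of $\cL^{-1}$ on $X$. Taking powers again, we may assume that $s_1,\dots,s_m$ are sections of the same very ample line bundle. By Lemma \ref{hasse}, we have $Z_{h+1}=Z_h\cap\{s_h=0\}$. Now apply Lemma \ref{slopes}.
\end{proof}

\subsection{Lefschetz theorem}
We use the following form of Bertini's connectedness theorem \cite[Theorem 2.1]{FL81}. Let $f:Y\to\BP^N$ be a morphism from an irreducible projective variety over an algebraically closed field. Then the preimage of every linear subspace of codimension less than $\dim f(Y)$ is nonempty and connected.

\begin{prop}\label{lefschetz}
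A finite \'etale cover of $X$ is split if its restriction to $X^\sus$ is split.
\end{prop}
\begin{proof}
Let $Y$ be a connected component of the cover, of degree $e$ over a connected component of $X$. Then $Y$ is smooth, hence irreducible, of dimension $n$. By Proposition \ref{equations}, the preimage $Y^\sus$ of $X^\sus$ is the preimage of a linear subspace of codimension at most $m$ under a finite morphism to a projective space. Since $m<2m-1=n$, it is nonempty and connected. If the cover is split over $X^\sus$, then $Y^\sus$ has at least $e$ connected components. So $e=1$.
\end{proof}

\section{Supersingular locus}
First, we recall the uniformization of the supersingular locus and the Bruhat--Tits stratification. Then we show that the strata are simply connected. Finally, we glue them along the building.

\subsection{Uniformization}
Let $V'$ be the totally positive definite hermitian space over $E$ that is isomorphic to $V$ at all finite places other than $v$. Then $V'_v$ is not split, so it has Witt index $m-1$. Let
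$$H'=U(V'),\qquad J=\SU(V'),$$
and identify $H'(\BA_f^v)$ with $H(\BA_f^v)$.

Let $\cN$ be the reduced $k$-scheme underlying the exotic smooth unitary Rapoport--Zink space of signature $(2m-1,1)$ for $E_v/\BQ_p$. See \cite[2.1]{LL22}. It is locally of finite type, and $H'(F_v)$ acts on it.

\begin{thm}[{\cite[Theorem 6.30]{RZ96}, \cite[(4.9)]{LL22}}]\label{unif}
For every small level $U$, there is an isomorphism
$$X_U^\sus\cong H'(F)\bsl\left(\cN\times H(\BA_f^v)/U^v\right).$$
These isomorphisms are compatible with the transition morphisms.
\end{thm}

At a place $w\neq v$ over $p$, the factor $H(F_w)/U_w$ records a lattice with a level structure in the rational Tate module of the \'etale factor, in the same way as at the places away from $p$.

For $g\in H(\BA_f^v)$, let
$$\Delta_{g,U}=H'(F)\cap gU^vg^{-1}.$$
The determinant of an element of $\Delta_{g,U}$ has norm $1$, so it is a unit at the ramified place $v$. It is also a unit at the other finite places. As in \ref{small}, neatness implies that $\Delta_{g,U}$ is torsion-free and contained in $J(F)$. It is discrete in $J(F_v)$ and acts freely on $\cN$. Thus
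\begin{equation}\label{pieces}
X_U^\sus\cong\coprod_g\Delta_{g,U}\bsl\cN,
\end{equation}
where $g$ runs over representatives of the finite set $H'(F)\bsl H(\BA_f^v)/U^v$, and each $\cN\to\Delta_{g,U}\bsl\cN$ is an \'etale $\Delta_{g,U}$-torsor.

\subsection{Bruhat--Tits strata}

\subsubsection{Stratification}
For a lattice $L\subset V'_v$, let $L^\sharp$ be $\pi$ times its dual lattice. We call $L$ a vertex lattice if $\pi L^\sharp\subset L\subset L^\sharp$. Then $L^\sharp/L$ is a nonsplit quadratic space over $\BF_p$ of positive even dimension. The chains of vertex lattices under inclusion form a simplicial complex $\cB$. It is the Bruhat--Tits building of $J(F_v)$ \cite{BT87}. In particular, it is contractible.

For a nonsplit quadratic space $T$ over $\BF_p$ of dimension $2d$, let $\Phi$ be the Frobenius on $T_k=T\otimes k$. Let $S_T$ be the variety of Lagrangian subspaces $R\subset T_k$ such that
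$$\dim(R\cap\Phi R)=d-1.$$

\begin{thm}[{\cite{Wu16}, \cite[2.3]{LL22}}]\label{BT}
(1) The variety $S_T$ is smooth and projective of dimension $d-1$. It has two connected components, one in each family of Lagrangian subspaces.

(2) There is a decomposition $\cN=\cN^+\coprod\cN^-$ into open and closed subschemes. Each $\cN^\pm$ is a locally finite union of closed subvarieties $\cV_L^\pm$ indexed by the vertex lattices, and $\cV_L^\pm$ is isomorphic to a connected component of $S_{L^\sharp/L}$.

(3) If $L+L'$ is a vertex lattice, then $\cV_L^\pm\cap\cV_{L'}^\pm=\cV_{L+L'}^\pm$ as sets. Otherwise the intersection is empty.
\end{thm}

\subsubsection{Simple connectedness}
The variety $S_T$ is Ogus' period space for supersingular K3 crystals \cite{Ogu79}. The fibration used in the next proof is a coordinate version of the one studied by Bragg and Lieblich \cite{BL18}.

\begin{lem}\label{DL}
Every finite \'etale cover of $S_T$ is split.
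\end{lem}
\begin{proof}
Let $S$ be a connected component and $c=d-1$. Write $T$ as the orthogonal sum of an anisotropic plane and $c$ hyperbolic planes with bases $e_i,e_i^*$. Over $k$, the anisotropic plane has an isotropic basis $f,f'$ with $(f,f')=1$, $\Phi f=f'$ and $\Phi f'=f$. Exchanging $f$ and $f'$ if necessary, we may assume that $S$ contains the span of $e_1,\dots,e_c,f$.

First, we find equations of an open subset of $S$. A Lagrangian subspace $R$ transverse to the span of $e_1^*,\dots,e_c^*,f'$ has a unique basis of the form
$$r_0=f-\sum_jx_je_j^*,\qquad r_i=e_i+x_if'+\sum_ja_{ij}e_j^*\quad(1\leq i\leq c),$$
where $(a_{ij})$ is alternating. It lies in $S$ if and only if the pairing between $R$ and $\Phi R$ has rank $1$. For $i,j\geq1$, we compute
\begin{gather*}
(r_0,\Phi r_0)=1,\qquad(r_i,\Phi r_0)=-x_i^p,\qquad(r_0,\Phi r_j)=-x_j,\\
(r_i,\Phi r_j)=a_{ij}-a_{ij}^p+x_ix_j^p.
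\end{gather*}
So $S$ has a dense open subset $Y_c$ defined by
\begin{equation}\label{AS}
a_{ij}^p-a_{ij}=x_ix_j^p-x_i^px_j,\qquad1\leq i<j\leq c.
\end{equation}

Second, we claim that $k(Y_c)$ and $k(t_1,\dots,t_c)$ have isomorphic perfect closures over $k$. This is clear for $c=0$. For $c\geq1$, the equations \eqref{AS} with $j=c$ are additive in $(x_c,a_{1c},\dots,a_{c-1,c})$. So the projection $Y_c\to Y_{c-1}$ is a subgroup scheme of $\BG_a^c$ over $Y_{c-1}$. It is smooth of relative dimension $1$, being \'etale over the line with coordinate $x_c$. Both $Y_c$ and $Y_{c-1}$ are irreducible by Theorem \ref{BT} (1). Thus the generic fiber is a smooth connected unipotent group of dimension $1$. Over the perfect closure of $k(Y_{c-1})$, it is isomorphic to $\BG_a$. The claim follows by induction.

By the claim, there is a dominant purely inseparable rational map from $\BP^c$ to $S$. Since $S$ is proper, it is defined on an open subset $\Omega\subset\BP^c$ whose complement has codimension at least $2$. By purity of the branch locus, $\Omega$ is simply connected. A connected finite \'etale cover of $S$ is irreducible, and its function field is separable over $k(S)$, hence linearly disjoint from $k(\Omega)$. So its pullback to $\Omega$ is connected, and it has degree $1$.
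\end{proof}

\subsection{Gluing}

\begin{prop}\label{RZ}
The schemes $\cN^\pm$ are connected, and every finite \'etale cover of $\cN$ is split.
\end{prop}
\begin{proof}
We treat $\cN^+$. It is connected because $\cB$ and the $\cV_L^+$ are. Let $Y\to\cN^+$ be finite \'etale, and let $\Sigma_L$ be the set of its sections over $\cV_L^+$. By Lemma \ref{DL}, evaluation at any point of $\cV_L^+$ identifies $\Sigma_L$ with the fiber of $Y$ there. If $L\subset L'$, then $\cV_{L'}^+\subset\cV_L^+$, and the restriction $\Sigma_L\to\Sigma_{L'}$ is bijective. These bijections are transitive, so they define a local system of finite sets on $\cB$. It is constant since $\cB$ is contractible.

For a global section $s=(s_L)_L$ of this local system, let
$$Y_s=\bigcup_Ls_L(\cV_L^+)\subset Y.$$
The union is locally finite, so $Y_s$ is closed. By Theorem \ref{BT} (3), $s_L$ and $s_{L'}$ agree at every point of $\cV_L^+\cap\cV_{L'}^+$. So $Y_s$ has exactly one point in each fiber. The finitely many sets $Y_s$ are disjoint and cover $Y$. Thus each of them is also open, and is a cover of degree $1$.
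\end{proof}

\section{Congruence subgroups}
In this section, we first recall the congruence subgroup property for $J$. Then we prove Theorems \ref{main} and \ref{csp}. Finally, we prove the corollaries.

\subsection{The group of higher rank}

\begin{thm}\label{higher}
Let $J$ be the special unitary group of a totally definite hermitian space over $E$ of dimension at least $4$. Let $v$ be a finite place at which $J$ has rank at least $2$, and $C\subset J(\BA_f^v)$ an open compact subgroup. Then every subgroup of finite index in $J(F)\cap C$ contains $J(F)\cap C'$ for some open subgroup $C'\subset C$.
\end{thm}

This is the triviality of the congruence kernel of $J$ for the set consisting of $v$ and the infinite places. By Rapinchuk and Tomanov, this kernel is central \cite[Theorem 9.24]{PR94}. As $J(F)$ is perfect, it is then dual to the metaplectic kernel \cite[Chapter 9]{PR94}. The latter is trivial by Prasad and Rapinchuk \cite{PrR96}, because the set contains a finite place at which $J$ is isotropic. The theorem applies to our group $J$, since $m-1\geq2$.

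\subsection{Proof of the main theorems}

\begin{prop}\label{tower}
Let $U$ be a small level and $Y\to X_U$ a finite \'etale cover. Then there is a small level $U'$, normal in $U$, such that the pullback of $Y$ to $X_{U'}$ is split.
\end{prop}
\begin{proof}
Let $g$ be one of the finitely many representatives in \eqref{pieces}, and $Y_g$ the pullback of $Y$ along
\begin{equation}\label{theta}
\cN\to\Delta_{g,U}\bsl\cN\subset X_U.
\end{equation}
By Proposition \ref{RZ}, $Y_g$ is a finite disjoint union of copies of $\cN^+$ and $\cN^-$. The group $\Delta_{g,U}$ acts on $Y_g$ and $\cN$. A subgroup of finite index preserves each connected component of both. By Theorem \ref{higher}, there is a small level $U'$, normal in $U$, such that this subgroup contains $\Delta_{g,U'}$. We take the same $U'$ for all the representatives $g$. Then the sections that split $Y_g$ are $\Delta_{g,U'}$-equivariant, so they descend. Thus the pullback of $Y$ to $\Delta_{g,U'}\bsl\cN$ is split.

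At level $U'$, we may choose the representatives in \eqref{pieces} of the form $gu$ with $u\in U^v$. By normality, $\Delta_{gu,U'}=\Delta_{g,U'}$. By the compatibility in Theorem \ref{unif}, the composition of the corresponding map $\cN\to X_{U'}$ with $X_{U'}\to X_U$ is \eqref{theta}. So the pullback of $Y$ to $X_{U'}^\sus$ is split. Now apply Proposition \ref{lefschetz} at level $U'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
As $\cX_U^\circ$ is proper over the complete local ring $\cO$, it has the same fundamental group as its special fiber. As it is also smooth, the specialization map
\begin{equation}\label{sp}
\wh\Gamma_U=\pi_1(\cX^\circ_{U,\BC})\to\pi_1(\cX_U^\circ)
\end{equation}
is surjective. See \cite[Expos\'e X]{SGA1}. For a small level $U'$ normal in $U$, the morphism $\cX_{U'}^\circ\to\cX_U^\circ$ is a connected finite \'etale cover. Under \eqref{sp}, it corresponds to the quotient $\Gamma_U/\Gamma_{U'}$. By Proposition \ref{tower}, these covers dominate all connected finite \'etale covers of $\cX_U^\circ$. Hence
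$$\pi_1(\cX_U^\circ)=\varprojlim_{U'}\Gamma_U/\Gamma_{U'}.$$
This is the closure of $\Gamma_U$ in $U^v$, which is $U^v\cap G(\BA_f^v)$ by strong approximation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{csp}]
Let $\phi$ be a homomorphism from $\Gamma=G(F)\cap K_vK^v$ to a finite group of order prime to $p$. Choose a small level $U$ with $U^v\cap G(\BA_f^v)\subset K^v$. Then $\Gamma_U\subset\Gamma$. By Grothendieck's specialization theorem \cite[Expos\'e X, 3.9]{SGA1}, \eqref{sp} induces an isomorphism between the maximal quotients of order prime to $p$. So $\phi|_{\Gamma_U}$ factors through \eqref{sp}. By Theorem \ref{main}, the kernel of $\phi$ contains some $\Gamma_{U'}$, which is a congruence subgroup.

For a subgroup of index less than $p$, apply this to the permutation action of $\Gamma$ on its cosets.
\end{proof}

\subsection{Proof of the corollaries}\label{proofcor}

\subsubsection{Perfect levels}
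\begin{lem}\label{local}
Let $w$ be a finite place of $F$ such that $V_w$ is split. Then $G(F_w)$ has a perfect open compact subgroup. If $w$ is unramified in $E$, the stabilizer of a self-dual lattice is perfect. If $w$ is exotic, the stabilizer of a $\pi$-modular lattice is perfect.
\end{lem}
\begin{proof}
Multiply the hermitian form by an invertible element of trace $0$, and choose a basis in which the resulting skew-hermitian form has matrix $\left(\begin{smallmatrix}0&1_m\\-1_m&0\end{smallmatrix}\right)$. Then $G(F_w)$ contains $\Sp_{2m}(\cO_{F_w})$, and contains $\SL_m(\cO_{E_w})$ via $a\mapsto\mathrm{diag}(a,{}^t\ol a^{-1})$. Both groups are perfect since $m\geq3$. So the closed subgroup $P$ that they generate is perfect. Conjugating by Weyl elements of $\Sp_{2m}$, we see that $P$ contains the integral points of all the root subgroups. Thus it is open and compact.

If $w$ is unramified in $E$, we may scale by a unit and take a basis of the given self-dual lattice. Its stabilizer is hyperspecial, and is generated by the integral points of the root subgroups because $G$ is simply connected. So it equals $P$.

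If $w$ is exotic, we may scale by $\pi^{-1}$ and take a basis of the given $\pi$-modular lattice \cite[Section 8]{Jac62}. An element of its stabilizer reduces modulo $\pi$ to an element of $\Sp_{2m}(\BF_p)$. After multiplication by an element of $\Sp_{2m}(\BZ_p)$, it is congruent to $1$. It is then a product of integral block unipotent matrices, which lie in $P$, and a matrix $\mathrm{diag}(a,{}^t\ol a^{-1})$ with $\det a\in\BZ_p^\times$. The last matrix lies in $P$, as $a\in\SL_m(\cO_{E_w})\GL_m(\BZ_p)$. So the stabilizer equals $P$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{solvable}]
Let $v_1,v_2$ be the two exotic places. Their residue characteristics are different by Definition \ref{exotic} (2). Let $\Gamma'$ be a normal subgroup of $\Gamma$ of prime index $\ell$. Then $\ell$ differs from one of the two residue characteristics. So $\Gamma'=G(F)\cap K'$ for an open normal subgroup $K'\subset K$ of index $\ell$, by Theorem \ref{csp}. By Lemma \ref{local}, $K'$ contains $K_{v_1}$ and $K_{v_2}$. Thus $\Gamma'$ again has $\pi$-modular level at $v_1$ and $v_2$. The first assertion follows by induction on the order of the solvable quotient.

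In particular, the profinite completion of the finitely generated group $H_1(\Gamma,\BZ)$ is $K^\ab$. Now $K$ contains, with finite index, a product of local open compact subgroups. Each factor has finite abelianization since its Lie algebra is perfect, and almost all factors are perfect by Lemma \ref{local}. So $K^\ab$ is finite, and the second assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{perfect}]
First, we choose the group. Let $m=7$, and let $F$ be the cubic subfield of $\BQ(\mu_9)$. The primes $17$ and $19$ split completely in $F$. Choose $E$ satisfying Definition \ref{exotic} (2) at one place over each of them, and unramified over $5$, $7$ and $13$. There is a space $V$ with signatures $(13,1),(14,0),(14,0)$ that is split at all finite places. Indeed, these conditions require $-\det V$ to fail to be a local norm at exactly two places. We thus have two exotic places. By Lemma \ref{local}, there is an open compact subgroup $K_0=\prod_wK_w$ with all factors perfect, which is $\pi$-modular at these two places. Let $\Gamma_0=G(F)\cap K_0$.

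Second, we shrink the level at two places. By the Chebotarev density theorem, there are arbitrarily large primes $\ell_1\equiv1\pmod4$ and $\ell_2\equiv2\pmod{455}$ that split completely in $E$. Take them distinct and large, and choose places $w_i\mid\ell_i$. Then $K_{w_i}\cong\SL_{14}(\BZ_{\ell_i})$. The Suzuki group $\Sz(8)$ is simple of order $2^6\cdot5\cdot7\cdot13$, and has an irreducible character of degree $14$ with values in $\BQ(\sqrt{-1})$ \cite{Suz62}. This character and the $13$-th symmetric power give absolutely irreducible perfect subgroups
$$B_1\cong\Sz(8)\subset\SL_{14}(\BF_{\ell_1}),\qquad B_2\cong\SL_2(\BF_{\ell_2})\subset\SL_{14}(\BF_{\ell_2}).$$
Let $K\subset K_0$ be obtained by replacing $K_{w_i}$ by the preimage of $B_i$, and let $\Gamma=G(F)\cap K$.

These preimages are perfect. Indeed, the abelianization of the first congruence subgroup of $\SL_{14}(\BZ_{\ell_i})$ is $\mathfrak{sl}_{14}(\BF_{\ell_i})$. This module is self-dual and has no nonzero $B_i$-invariants by Schur's lemma, so its $B_i$-coinvariants vanish. Thus $K$ is perfect, and $H_1(\Gamma,\BZ)=0$ by Corollary \ref{solvable}.

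Third, $\Gamma$ is torsion-free. The first congruence subgroups are torsion-free, so an element $\gamma\in\Gamma$ of prime order has images of the same order in $B_1$ and $B_2$. The only common prime factor of the orders of $B_1$ and $B_2$ is $2$. The only involution in $B_2$ is $-1$, so $\gamma=-1$. But $-1\notin B_1$, a contradiction.

Finally, fix $\ell_2$ and let $\ell_1$ grow. Let $b=|\Sz(8)|$. For $1\neq\gamma\in\Gamma$, the element $\gamma^b$ is nontrivial and lies in the principal congruence subgroup $\Gamma_0(w_1)$, which is normal in $\Gamma_0$. The cocompact lattice $\Gamma_0$ has only finitely many conjugacy classes of translation length below a given bound. Each nontrivial one is contained in $\Gamma_0(w_1)$ for only finitely many $w_1$. So the injectivity radius of $\Gamma\bsl\BB$ tends to infinity.
\end{proof}

\subsubsection{Superrigidity}
The last step of the following proof is the argument of Bass, Milnor and Serre \cite[Section 16]{BMS67}.

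\begin{proof}[Proof of Corollary \ref{superrigid}]
Let $\rho:\Gamma\to\GL_r(L)$ be a homomorphism, where $\Gamma=G(F)\cap K$. Since $\Gamma$ is finitely generated, $\rho$ is integral at almost all primes of $L$. By the Chebotarev density theorem, we may choose such a prime, with completion $\BQ_\ell$ for some odd $\ell\neq p$, whose Frobenius generates the cyclic group $\Gal(L(\mu_p)/L)$. Then $\ell$ has order greater than $r$ modulo $p$. So all continuous finite quotients of closed subgroups of $\GL_r(\BZ_\ell)$ have order prime to $p$. By Theorem \ref{csp}, $\rho$ extends to a continuous homomorphism $K\to\GL_r(\BZ_\ell)$.

Choose an open subgroup $\prod_wC_w\subset K$ mapping into the first congruence subgroup, which is a torsion-free pro-$\ell$ group. For $w\nmid\ell$, the image of $C_w$ is finite, hence trivial. On $\prod_{w\mid\ell}C_w$, the homomorphism is $\ell$-adic analytic. As $\Res_{F/\BQ}G$ is semisimple and simply connected, its differential comes from an algebraic representation over $\BQ_\ell$, and the two agree on an open subgroup. So this representation agrees with $\rho$ on a subgroup of finite index in $\Gamma$. Since that subgroup is Zariski dense in $\Res_{F/\BQ}G$, the representation is defined over $L$.
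\end{proof}

\end{document}
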